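\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,bbm}
\usepackage[a4paper]{geometry}

\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\VMO}{VMO}
\DeclareMathOperator{\BMO}{BMO}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbS}{{\mathbb S}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bs}{{\mathbf s}}
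\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbbm{1}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{corollary}[theorem]{\bf Corollary}

\begin{document}

\title[Uniqueness of weak solutions]{Uniqueness of weak solutions of the cubic Szeg\H{o} equation and of the half-wave maps equation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every distributional solution of the cubic Szeg\H{o} equation on the circle is a trajectory of the flow constructed by G\'erard and Pushnitski, and we find equations which characterise this flow on the whole Hardy class $H^2$. By a related argument, we prove that finite energy weak solutions of the half-wave maps equation, on the line and on the circle, are unique and conserve energy. Uniqueness holds in a larger class of Onsager type, and on the circle the half-wave maps flow extends to $\VMO$.
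\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and main results}\label{sec.a}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Weak solutions of the cubic Szeg\H{o} equation}
We write $H^p$ for the Hardy classes of the unit circle $\bbT$ and $\bbP$ for the projection onto non-negative frequencies. The cubic Szeg\H{o} equation
\begin{equation}
i\partial_tu=\bbP(\abs{u}^2u)
\label{a1}
\end{equation}
was proposed by G\'erard and Grellier \cite{GG} as a model of Hamiltonian evolution without dispersion. Its Lax operator is the anti-linear Hankel operator $H_uf=\bbP(u\overline f)$. Our starting point consists of the following results of G\'erard and Pushnitski \cite{GP}.
\begin{enumerate}[\rm (A)]
\item
For $u\in H^2$, define $H_u$ on its maximal domain. Then $H_u^2$ is self-adjoint and non-negative, and it depends continuously on $u\in H^2$ in the strong resolvent sense.
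\item
The flow of \eqref{a1} on smooth data extends to a group $\Phi(t)$, $t\in\bbR$, of continuous maps of $H^2$. It has continuous trajectories and preserves the $H^2$ norm. It also maps $H^4$ to itself and preserves the $H^4$ norm.
\end{enumerate}
Statement (B) concerns limits of smooth solutions. It leaves open whether \eqref{a1} has other solutions, even in the energy space $H^4$. It also does not say which equation $\Phi(t)u_0$ satisfies when the cubic term is not integrable. We answer both questions.

Let $I$ be an interval. A \emph{weak solution} of \eqref{a1} is a function $u\in L^3_{\rm loc}(I;H^3)$ which satisfies \eqref{a1} in the sense of distributions. This is the largest class in which $\abs{u}^2u$ is locally integrable. The Fourier coefficients of a weak solution have absolutely continuous representatives, and these define $u(t)$ for every $t\in I$.

\begin{theorem}\label{thm.a1}
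Let $u$ be a weak solution of \eqref{a1} on $I$. Then $u(t)\in H^2$ and
$$
u(t)=\Phi(t-s)u(s)\quad\text{for all } s,t\in I.
$$
For every $u_0\in H^4$ there is exactly one weak solution on $\bbR$ with $u(0)=u_0$, and its $H^2$ and $H^4$ norms are constant.
\end{theorem}

For $u\in H^2$ and $\alpha>0$, put
\begin{equation}
R_\alpha=(1+\alpha H_u^2)^{-1},\qquad v_\alpha=R_\alpha u,\qquad w_\alpha=R_\alpha\1,
\label{a2}
\end{equation}
where $\1$ is the constant function $1$. One should think of $v_\alpha$ and $w_\alpha$ as holomorphic substitutes for the truncations $u/(1+\alpha\abs{u}^2)$ and $1/(1+\alpha\abs{u}^2)$. Like these truncations, they are bounded independently of $u$, see Lemma~\ref{lma.b1}. Hence the equations
\begin{equation}
i\partial_tv_\alpha=\bbP(\abs{u}^2v_\alpha),\qquad
i\partial_tw_\alpha=\bbP(\abs{u}^2w_\alpha)-\alpha^{-1}(\1-w_\alpha)
\label{a3}
\end{equation}
make sense in distributions for any $u\in L^2_{\rm loc}(I;H^2)$. If they hold for all $\alpha>0$, we call $u$ a \emph{renormalised solution} of \eqref{a1}.

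\begin{theorem}\label{thm.a2}
\begin{enumerate}[\rm (i)]
\item
Every weak solution of \eqref{a1} is a renormalised solution.
\item
A function $u\in L^2_{\rm loc}(I;H^2)$ is a renormalised solution if and only if there exists $u_0\in H^2$ such that $u(t)=\Phi(t)u_0$ for almost all $t\in I$.
\end{enumerate}
\end{theorem}

\subsection{Weak solutions of the half-wave maps equation}
The same point of view applies to the quasilinear, energy-critical equation
\begin{equation}
\partial_t\bu=\bu\times\abs{D}\bu,\qquad \bu(t,\cdot):\bbR\to\bbS^2,
\label{a4}
\end{equation}
introduced in \cite{ZS,LS}. We regard maps on the circle as $2\pi$-periodic maps on $\bbR$. For $1<p<\infty$, put
$$
E_p(\bu)=\int_\Lambda\int_\bbR\frac{\abs{\bu(x)-\bu(y)}^p}{(x-y)^2}\,dy\,dx,
$$
where $\Lambda=\bbR$ in the case of the line and $\Lambda$ is a period in the case of the circle. This is the $p$'th power of the $W^{1/p,p}$ seminorm, and $E_2$ is the energy.

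Using the Pauli matrices, we identify $\bu$ with $U=u_1\sigma_1+u_2\sigma_2+u_3\sigma_3$. Then $U=U^*$, $U^2=1$, and \eqref{a4} becomes $\partial_tU=-\frac i2[U,\abs{D}U]$. Let
$$
d\mu(x)=\frac{dx}{\pi(1+x^2)},
$$
and let $\calM$ be the set of all measurable maps $\bbR\to\bbS^2$, with the metric of $L^2(\mu)$. A \emph{weak solution} of \eqref{a4} is a map $U\in C(I;\calM)$ such that for all $\varphi\in C_0^\infty(\bbR)$,
\begin{equation}
\frac{d}{dt}\int_\bbR U\varphi\,dx=\calN(U,\varphi):=\frac{i}{4\pi}\,{\rm p.v.}\!\iint[U(x),U(y)]\,\frac{\varphi(x)-\varphi(y)}{(x-y)^2}\,dx\,dy.
\label{a5}
\end{equation}
Weak and strong convergence coincide in $\calM$. Sets of bounded energy are compact in $\calM$, so continuity in time is automatic for distributional solutions of bounded energy.

Let $H^p(\mu)\subset L^p(\mu)$ be the Hardy classes obtained from $H^p$ by a conformal map of the disk onto the upper half-plane $\bbC_+$ which sends $0$ to $i$. Let $\Pi$ be the orthogonal projection onto $H^2(\mu)$, and let $T_Uf=\Pi(Uf)$ be the Toeplitz operator, acting on matrix-valued functions. For $z\in\bbC_+$ and small $\kappa$, put
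\begin{equation}
\psi=(1-\kappa T_U)^{-1}\1,\qquad
\omega=(\partial_z\psi)\psi^{-1}=\sum_{n=1}^\infty\kappa^n\omega_n(z),
\label{a6}
\end{equation}
where $\1$ now stands for the constant identity matrix. We call a weak solution of \eqref{a4} \emph{renormalised} if
\begin{equation}
\partial_t\omega_n+\partial_z\omega_{n+1}=[\omega_1,\omega_n]\quad\text{on } I\times\bbC_+,\quad n\geq1.
\label{a7}
\end{equation}

\begin{theorem}\label{thm.a3}
\begin{enumerate}[\rm (i)]
\item
Let $U$ be a weak solution of \eqref{a4} such that for every compact interval $I'\subset I$,
\begin{equation}
\int_{I'}\int_\bbR\abs{U(t,x+h)-U(t,x)}^3\,d\mu(x)\,dt=o(\abs{h}),\quad h\to0.
\label{a8}
\end{equation}
Then $U$ is renormalised.
\item
Two renormalised solutions which agree at one time agree on $I$.
\end{enumerate}
\end{theorem}

No decay or periodicity is assumed here. Condition \eqref{a8} holds if $E_p(U(t))$ is locally integrable in time for some $p\leq3$, see Lemma~\ref{lma.c3}. This leads to unconditional well-posedness in the energy space.

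\begin{corollary}\label{cr.a4}
Consider \eqref{a4} on the line or on the circle, and let $E_2(U_0)<\infty$. On any interval $I\ni0$ there is exactly one weak solution with $U(0)=U_0$ and $E_2(U(\cdot))\in L^1_{\rm loc}(I)$. Its energy is constant, and $U(t)$ depends continuously on $(t,U_0)$ with respect to the norm $\norm{\cdot}_{L^2(\mu)}+E_2(\cdot)^{1/2}$.
\end{corollary}

On the circle, renormalised solutions exist far beyond the energy space. Let $\calM_{\rm per}$ be the set of $2\pi$-periodic elements of $\calM$.

\begin{theorem}\label{thm.a5}
\begin{enumerate}[\rm (i)]
\item
For every $U_0\in\calM_{\rm per}\cap\VMO$, in particular for every continuous $U_0\in\calM_{\rm per}$, there is a unique renormalised solution on $\bbR$ with $U(0)=U_0$. It stays in $\calM_{\rm per}\cap\VMO$, and $U(t)$ depends continuously on $(t,U_0)$ in the norm of $L^2\cap\BMO$.
\item
For these solutions, $E_2(U(t))=E_2(U_0)$ and $E_p(U(t))\leq C_pE_p(U_0)$ for all $t$ and all $1<p<\infty$.
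\item
A global renormalised solution exists for all $U_0$ in a dense $G_\delta$ subset of $\calM_{\rm per}$.
\end{enumerate}
\end{theorem}

A map with jump discontinuities shows that $o(\abs{h})$ cannot be replaced by $O(\abs{h})$ in Theorem~\ref{thm.a3}(i), and that $\VMO$ cannot be replaced by $\BMO$ in Theorem~\ref{thm.a5}(i). It also shows that the analogue of (B) is false for \eqref{a4}. See Proposition~\ref{prp.d2}.

\subsection{Discussion}
Uniqueness for \eqref{a1} was proved in $W^{1/2,2}$ in \cite{GG} and in $\BMO$ in \cite{GK}. Both spaces are contained in every $L^p$ with $p<\infty$, and the argument of Yudovich type used in \cite{GG} depends on this. The extensions of (B) to the line \cite{GP2} and to matrices \cite{GLM} again concern limits of smooth solutions. For dispersive equations, uniqueness at low regularity is usually derived from oscillations in time, as in \cite{Zhou}, and it may fail for sufficiently weak notions of solution \cite{Christ}. Equation \eqref{a1} has no linear part to produce such oscillations.

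The Lax pair for \eqref{a4} is due to G\'erard and Lenzmann \cite{GL1}, and for smooth solutions \eqref{a7} is a reformulation of it. These authors proved global well-posedness for rational data on the line in \cite{GL2}. In \cite{GL3} they extended the flow on the circle from rational data to the energy space, with conservation of energy; see also \cite{TT} on well-posedness in the energy space. We therefore claim no novelty for the existence part of Corollary~\ref{cr.a4}. What is new, to our knowledge, is that there are no other weak solutions. Thus all solutions obtained by compactness arguments coincide, and none of them gains or loses energy by bubbling. As an illustration, in Appendix~A we obtain the continuum limit of the classical Haldane--Shastry spin chain for all finite energy data and all times. The rigorous study of this limit was begun by Lenzmann and Sok \cite{LSok}.

Both uniqueness proofs rest on the same observation. At a real point outside the convex hull of the spectrum, the resolvent of the Lax operator maps $\1$ to a \emph{bounded} function, however rough the symbol is. Powers of the Lax operator do not have this property. For Toeplitz operators the observation is the classical factorisation of positive matrix functions \cite{WM}. For Hankel operators it should be compared with the identities $\abs{\theta_{j1}}^2+\abs{\theta_{j2}}^2=1$ in Timotin's theorem \cite{Timotin}, which describes the graph of a Hankel operator in \cite{GP}.

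The scheme of renormalisation is borrowed from DiPerna and Lions \cite{DL}. The commutator estimate in Section~\ref{sec.c} and condition \eqref{a8} are modelled on the work on Onsager's conjecture \cite{CET,CCFS}; for the Euler equations, such a condition yields conservation of energy. The iteration in the proof of Theorem~\ref{thm.a3}(ii) is Ovsyannikov's \cite{Ovs}. The flow in Section~\ref{sec.d} is given by the explicit formula of \cite{GL3}, written on the whole of $L^2$. Lemma~\ref{lma.d1} is a variant of the stability principle of \cite{GL3} and of the Wold decomposition argument of \cite{GP}; its proof uses only the compactness of a Hankel operator.

We do not know whether weak solutions of \eqref{a4} which violate \eqref{a8} can fail to be unique, and we do not treat \eqref{a1} on the line.

\subsection{The structure of the paper}
Section~\ref{sec.b} contains the proof of Theorems~\ref{thm.a1} and \ref{thm.a2}. The remaining sections are independent of it. Theorem~\ref{thm.a3} is proved in Section~\ref{sec.c}, and Theorem~\ref{thm.a5} and Corollary~\ref{cr.a4} in Section~\ref{sec.d}.

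\subsection{Notation}
Inner products are linear in the first argument. On $\bbT$ we use the normalised Lebesgue measure, and $\jap{f,g}$ also denotes the pairing between $L^1$ and $L^\infty$. Fourier coefficients are denoted by $\wh f_n$, Fej\'er means by $K_Nf$, and the shift operator on $H^2$ by $S$. For matrices, $\abs{\cdot}$ is the Hilbert--Schmidt norm. On $\bbR$ we write $\tau_hf=f(\cdot+h)$ and $\delta_hf=\tau_hf-f$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The cubic Szeg\H{o} equation}\label{sec.b}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{A pointwise bound for the resolvent}

\begin{lemma}\label{lma.b1}
Let $u\in H^\infty$, $\alpha>0$, and let $p$ be a polynomial of degree $n$. Then
\begin{equation}
\abs{R_\alpha p}^2+\alpha\abs{H_uR_\alpha p}^2\leq(2n+1)\norm{p}_{H^2}^2\quad\text{a.e. on }\bbT.
\label{b1}
\end{equation}
For every $u\in H^2$ we have $\abs{w_\alpha}^2+\alpha\abs{v_\alpha}^2\leq1$ a.e. on $\bbT$.
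\end{lemma}
\begin{proof}
Put $f=R_\alpha p$ and $g=H_uf$, so that $\alpha H_ug=p-f$. Then there are $a,b\in zH^2$ such that
$$
u\overline f=g+\overline a,\qquad \alpha u\overline g=p-f+\overline b.
$$
Multiply the first relation by $\alpha\overline g$ and the second one by $\overline f$. Comparing the results, we get
$$
\abs{f}^2+\alpha\abs{g}^2=p\overline f+\overline{bf-\alpha ag}.
$$
The last term has only negative frequencies. Hence the $k$'th Fourier coefficient of the left hand side vanishes for $k>n$, and is bounded by $\norm{p}\norm{f}\leq\norm{p}^2$ for $0\leq k\leq n$. Since the left hand side is real, \eqref{b1} follows.

For $u\in H^\infty$ we have $v_\alpha=H_uw_\alpha$, so the second claim is \eqref{b1} with $p=\1$. It extends to $u\in H^2$ by (A).
\end{proof}

We will use the following consequence of the lemma and of (A). If $u_N\to u$ in $L^2_{\rm loc}(I;H^2)$, then the corresponding functions $v_\alpha$, $w_\alpha$ are uniformly bounded and converge locally in measure on $I\times\bbT$. Also $\abs{u_N}^2\to\abs{u}^2$ in $L^1_{\rm loc}$. Therefore
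\begin{equation}
\text{every term of \eqref{a3} converges in the sense of distributions.}
\label{b2}
\end{equation}

\subsection{Proof of Theorem~\ref{thm.a2}(i): weak solutions are renormalised}
Let $u$ be a weak solution and let $u_N=K_Nu$. Then $u_N\to u$ in $L^3_{\rm loc}(I\times\bbT)$, and
$$
i\partial_tu_N=\bbP(\abs{u_N}^2u_N+F_N),\qquad
F_N=K_N(\abs{u}^2u)-\abs{u_N}^2u_N,
$$
where $F_N\to0$ in $L^1_{\rm loc}(I\times\bbT)$. Fix $N$ and $\alpha$. Write $H$, $R$, $v$, $w$ for the objects associated with $u_N$, and put
$$
Tf=\bbP(\abs{u_N}^2f),\qquad Gf=\bbP(F_N\overline f).
$$
By the identity underlying the Lax pair \cite[Section 3]{GG}, the Hankel operator with the symbol $\bbP(\abs{u_N}^2u_N)$ equals $TH+HT-H^3$. Thus
$$
\partial_tH=-i(TH+HT-H^3+G).
$$
Taking the anti-linearity of $H$ into account, we obtain
$$
i\partial_t(H^2)=[T,H^2]+[G,H],\qquad
i\partial_tR=[T,R]-\alpha R[G,H]R.
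$$
Since $i\partial_tu_N=Tu_N+\bbP F_N$ and $T\1=H^2\1$, this gives
\begin{equation}
\begin{aligned}
i\partial_tv&=Tv+R\,\bbP F_N-\alpha R[G,H]v,\\
i\partial_tw&=Tw-\alpha^{-1}(\1-w)-\alpha R[G,H]w.
\end{aligned}
\label{b3}
\end{equation}
For a polynomial $p$ and for $f=v$ or $f=w$, the symmetry $\jap{Hf_1,f_2}=\jap{Hf_2,f_1}$ yields
$$
\jap{R[G,H]f,p}=\jap{F_N,(Hf)(Rp)}-\overline{\jap{F_N,f\,HRp}}.
$$
Also $\jap{R\,\bbP F_N,p}=\jap{F_N,Rp}$. By Lemma~\ref{lma.b1}, the functions
$$
Rp,\quad HRp,\quad w,\quad Hw=v,\quad Hv=\alpha^{-1}(\1-w)
$$
are bounded uniformly in $N$ and $t$. So each Fourier coefficient of the terms in \eqref{b3} which contain $F_N$ or $G$ is $O(\norm{F_N(t)}_{L^1})$. Letting $N\to\infty$ and using \eqref{b2}, we arrive at \eqref{a3}. \qed

\subsection{Two auxiliary lemmas}

\begin{lemma}\label{lma.b2}
Let $f,g$ be bounded measurable functions on $I\times\bbT$ with values in $H^\infty$, whose Fourier coefficients are continuous in $t$. Suppose $i\partial_tf=\bbP F$ and $i\partial_tg=\bbP G$ with $F,G\in L^1_{\rm loc}(I\times\bbT)$. Then $\jap{f,g}$ is locally absolutely continuous, and
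$$
i\frac d{dt}\jap{f,g}=\jap{F,g}-\jap{f,G}.
$$
\end{lemma}
\begin{proof}
The expression $\jap{K_Nf,g}$ is a finite sum of products of Fourier coefficients, and so
$i\frac d{dt}\jap{K_Nf,g}=\jap{K_NF,g}-\jap{f,K_NG}$. Integrate in $t$ and use the convergence $K_NF\to F$, $K_NG\to G$ in $L^1_{\rm loc}$.
\end{proof}

\begin{lemma}\label{lma.b3}
Let $A$, $B$ be self-adjoint operators in separable Hilbert spaces $\mathcal X_1$, $\mathcal X_2$. Let $Y(t):\mathcal X_1\to\mathcal X_2$ be a uniformly bounded, weakly measurable family of operators, defined on a subset $I_0\subset I$ of full measure. Suppose that for some $s\in I$,
$$
i\jap{Y(t)f,g}=\int_s^t\bigl(\jap{Y(t')f,Bg}-\jap{Y(t')Af,g}\bigr)dt'
$$
for all $t\in I_0$, $f\in\Dom A$ and $g\in\Dom B$. Then $Y=0$.
\end{lemma}
\begin{proof}
The right hand side defines a weakly continuous extension of $Y$ to $I$, with $Y(s)=0$. As a form on $\Dom A\times\Dom B$, equipped with the graph norms, this extension is Lipschitz in $t$. Let $f$ and $g$ have bounded spectral supports with respect to $A$ and $B$. Then the product rule applies to $\jap{Y(t)e^{-itA}f,e^{-itB}g}$ and shows that the derivative of this function vanishes. Hence the function is zero, and the claim follows by density.
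\end{proof}

\subsection{Proof of Theorem~\ref{thm.a2}(ii): renormalised solutions are unique}
Smooth solutions are renormalised by part (i). By (B) and \eqref{b2}, so is $\Phi(t)u_0$ for any $u_0\in H^2$.

Conversely, let $u$ be a renormalised solution. Below $\alpha$ and $\beta$ run over the positive rationals. By \eqref{a3}, the functions $v_\alpha$, $w_\alpha$ have representatives with continuous Fourier coefficients. Let $I_0$ be the set of full measure on which $u(t)\in H^2$ and all these representatives are given by \eqref{a2}. The differential equations below are understood in the integrated form, between points of $I_0$.

Fix $s\in I_0$, and let $\wt u(t)=\Phi(t-s)u(s)$. We mark the objects associated with $\wt u$ by a tilde. We will show that $u=\wt u$ on $I_0$.

\emph{Step 1: the spectral measure is constant.}
Note that $\alpha^{-1}(\1-w_\alpha)=H_u^2w_\alpha$. By Lemma~\ref{lma.b2},
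$$
i\frac d{dt}\jap{w_\alpha,w_\beta}=\jap{w_\alpha,H_u^2w_\beta}-\jap{H_u^2w_\alpha,w_\beta}=0.
$$
Letting $\beta\to0$, we see that $\jap{R_\alpha\1,\1}$ is constant on $I_0$. Therefore the spectral measure $\rho$ of $H_{u(t)}^2$, corresponding to the vector $\1$, does not depend on $t\in I_0$. It is the same for $u$ and for $\wt u$.

Let $A$ be the operator of multiplication by the variable $\lambda\geq0$ in $L^2(\rho)$, and let $e\in L^2(\rho)$ be the constant function $1$. Consider the isometries
$$
V(t):L^2(\rho)\to H^2,\qquad V(t)f=f(H_{u(t)}^2)\1,\qquad t\in I_0.
$$
Let $\calD$ be the linear span of the functions $r_\alpha(\lambda)=(1+\alpha\lambda)^{-1}$. The set $(1+A)\calD$ contains $r_\alpha$ for all $\alpha\neq1$, and so it is dense. Hence $\calD$ is a core for $A$. For $f\in\calD$, the function $Vf$ is bounded and satisfies
$$
i\partial_tVf=\bbP(\abs{u}^2Vf)-VAf.
$$

\emph{Step 2: a triangular system.}
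Multiplying the last equation by $z^k$, $k\geq0$, we get
$$
i\partial_t(z^kVf)=\bbP(\abs{u}^2z^kVf)-z^kVAf-\sum_{j=1}^kb_j(f)z^{k-j},
$$
where $b_j(f)=\jap{z^j\abs{u}^2Vf,\1}\in L^1_{\rm loc}(I)$. Put
$$
X_k=V^*S^kV,\qquad \xi_k=V^*(S^*)^kv_\beta.
$$
Apply Lemma~\ref{lma.b2} to the pairs $z^kVf$, $Vg$ and $z^kVf$, $v_\beta$. In both cases the two terms which contain $\abs{u}^2$ explicitly cancel. For $f,g\in\calD$ we obtain
\begin{align}
i\frac d{dt}\jap{X_kf,g}&=\jap{X_kf,Ag}-\jap{X_kAf,g}-\sum_{j=1}^kb_j(f)\jap{X_{k-j}e,g},
\label{b4}\\
i\frac d{dt}\jap{f,\xi_k}&=-\jap{Af,\xi_k}-\sum_{j=1}^kb_j(f)\jap{e,\xi_{k-j}}.
\label{b5}
\end{align}

\emph{Step 3: $X_k=\wt X_k$ and $b_k=\wt b_k$ for all $k\geq1$.}
We argue by induction; note that $X_0=\wt X_0=1$. Assume that the claim holds for all indices less than $k$, and let $Y=X_k-\wt X_k$. Then $\norm{Y}\leq2$, $Y(s)=0$, and by \eqref{b4},
\begin{equation}
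i\frac d{dt}\jap{Yf,g}=\jap{Yf,Ag}-\jap{YAf,g}-\bigl(b_k(f)-\wt b_k(f)\bigr)\jap{e,g}.
\label{b6}
\end{equation}
The last term is absent if $g\perp e$. The set $\calD\cap e^\perp$ is dense in $\Dom A\cap e^\perp$ in the graph norm of $A$. So \eqref{b6} without the last term holds for all $f\in\Dom A$ and $g\in\Dom A\cap e^\perp$.

Let $P$ be the orthogonal projection onto $e^\perp$, and let $B=PA$ on the domain $\Dom A\cap e^\perp$. This operator is symmetric and non-negative in $e^\perp$. Given $h\in e^\perp$, choose $c\in\bbC$ such that $g=(1+A)^{-1}(h-ce)$ is orthogonal to $e$. This is possible because $\jap{(1+A)^{-1}e,e}>0$, and then $(1+B)g=h$. Thus $B$ is self-adjoint.

Since $S^*\1=0$, the range of $Y$ lies in $e^\perp$, and so $\jap{Yf,Ag}=\jap{Yf,Bg}$. Lemma~\ref{lma.b3} now gives $Y=0$. Returning to \eqref{b6} with $g=r_1$, we find that $b_k(f)=\wt b_k(f)$ almost everywhere.

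\emph{Step 4: conclusion.}
Let $k\geq0$, and assume that $\xi_j=\wt\xi_j$ for $j<k$. By Step 3, the sums in \eqref{b5} for $u$ and for $\wt u$ coincide. Lemma~\ref{lma.b3} with $\mathcal X_2=\bbC$ and $B=0$ gives $\xi_k=\wt\xi_k$. So this equality holds for all $k$. Since $\jap{e,\xi_k}=\jap{z^k,v_\beta}$, we have $v_\beta=\wt v_\beta$ on $I_0$. Letting $\beta\to0$, we get $u=\wt u$ on $I_0$. \qed

\subsection{Proof of Theorem~\ref{thm.a1}}
By Theorem~\ref{thm.a2}, a weak solution coincides with a trajectory of $\Phi$ for almost all $t$. Both have continuous Fourier coefficients, so they coincide for all $t$.

Now let $u_0\in H^4$ and $u(t)=\Phi(t)u_0$. By (B), the $H^2$ and $H^4$ norms of $u(t)$ are constant. In particular, $\abs{u}^2\in L^\infty(\bbR;L^2)$. As $\alpha\to0$, we have $v_\alpha\to u$ in $L^2_{\rm loc}(\bbR;H^2)$, and the first equation of \eqref{a3} becomes \eqref{a1}. \qed

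%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Uniqueness for the half-wave maps equation}\label{sec.c}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The weak formulation}
For $\varphi\in C_0^\infty(\bbR)$, the kernel in \eqref{a5} is the sum of an integrable function on $\bbR^2$ and of the kernel $\varphi'(x)/(x-y)$, restricted to $\abs{x-y}<1$. The latter defines a bounded operator on $L^2(\bbR)$. Hence the quadratic map $\calN(\cdot,\varphi)$ is well defined on matrix functions of class $L^\infty$. On bounded subsets of $L^\infty$, it is bounded and continuous with respect to the metric of $L^2(\mu)$. In particular, limits of weak solutions in $C(I;\calM)$ are weak solutions.

We will use Cauchy's formula in the form
\begin{equation}
\partial_z\Pi f(z)=\frac1{2\pi i}\int_\bbR\frac{f(x)}{(x-z)^2}\,dx,\qquad f\in L^2(\mu),\quad z\in\bbC_+.
\label{c1}
\end{equation}
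Let $V$ be a Hermitian matrix function, bounded together with all its derivatives. Then $Q=\partial_z\Pi V$ belongs to $H^\infty(\mu)$ and has the boundary values $\frac12(V'+i\abs{D}V)$. Thus $V'=Q+Q^*$ and $i\abs{D}V=Q-Q^*$, which gives
\begin{equation}
\tfrac i2[V,\abs{D}V]+\tfrac12(V^2)'=VQ+Q^*V.
\label{c2}
\end{equation}

\subsection{Factorisation}
Let $\calB$ be the set of measurable Hermitian matrix functions on $\bbR$ whose operator norm is at most $1$ almost everywhere. For $V\in\calB$ and $\abs{\kappa}<1$, put $\psi_V=(1-\kappa T_V)^{-1}\1$. By the M.~Riesz theorem, we can fix $\kappa_0\in(0,\frac12]$ such that $\kappa_0\norm{\Pi}_{L^3(\mu)\to L^3(\mu)}\leq\frac12$.

\begin{lemma}\label{lma.c1}
Let $V,\wt V\in\calB$ and $0<\kappa\leq\kappa_0$. The following statements hold with absolute constants.
\begin{enumerate}[\rm (i)]
\item
The matrix $J=\psi_V^*(1-\kappa V)\psi_V$ is constant a.e. on $\bbR$, and $\frac23\leq J\leq2$. The functions $\psi_V$ and $\psi_V^{-1}$ belong to $H^\infty(\mu)$ and are bounded by $C$.
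\item
$\norm{\psi_V-\psi_{\wt V}}_{L^3(\mu)}\leq C\norm{V-\wt V}_{L^3(\mu)}$.
\item
$\norm{\delta_h\psi_V}_{L^3(\mu)}\leq C\bigl(\norm{\delta_hV}_{L^3(\mu)}+\abs{h}\bigr)$ for $\abs{h}\leq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Put $M=1-\kappa V$ and $g=(M\psi_V)^*$. The equation $\Pi(M\psi_V)=\1$ says that $g\in H^2(\mu)$ and $g(i)=\1$. The function $g\psi_V=\psi_V^*M\psi_V$ belongs to $H^1(\mu)$ and is Hermitian on $\bbR$. Hence it is constant and equal to $\psi_V(i)$. This matrix is the compression of $(1-\kappa T_V)^{-1}$ to the constants, so it lies between $\frac23$ and $2$. Since $M\geq\frac12$, the function $\psi_V$ is bounded, and so is $\psi_V^{-1}=J^{-1}g$.

(ii) The operator $(1-\kappa T_V)^{-1}$ has norm at most $2$ in $H^3(\mu)$. It remains to use (i) and the identity
$$
\psi_V-\psi_{\wt V}=\kappa(1-\kappa T_V)^{-1}\Pi\bigl((V-\wt V)\psi_{\wt V}\bigr).
$$

(iii) We have $\Pi(\tau_hM\,\tau_h\psi_V)=\Pi(\tau_hg^*)=g(i+h)^*$. Therefore
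$$
\tau_h\psi_V=\psi_{\tau_hV}\,g(i+h)^*.
$$
As $g$ is bounded and holomorphic, $\abs{g(i+h)-\1}\leq C\abs{h}$. Now apply (ii).
\end{proof}

For complex $\abs{\kappa}\leq\frac12$ we have $\norm{\psi_V-\1}_{L^2(\mu)}\leq C\abs{\kappa}$. So for $z$ in a compact subset of $\bbC_+$, the function $\omega$ of \eqref{a6} is holomorphic and bounded near $\kappa=0$, uniformly in $V\in\calB$. In particular, there is an absolute constant $C_0\geq1$ such that
\begin{equation}
\abs{\omega_n(z)}\leq C_0^n,\qquad \abs{z-i}\leq\tfrac12,\quad n\geq1.
\label{c3}
\end{equation}
Note also that $\omega_1=\partial_z\Pi V$. The operator $T_V$ is strongly continuous in $V\in\calB$ for the metric of $L^2(\mu)$. Hence each $\omega_n$ depends continuously on $V$, locally uniformly in $z$.

\begin{lemma}\label{lma.c2}
Let $V:I\to\calB$ be Lipschitz in $t$ with values in $L^\infty$, and let all $x$-derivatives of $V$ be bounded. Put
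$$
\calR=\partial_tV+\tfrac i2[V,\abs{D}V]+\tfrac12(V^2)'.
$$
Let $0<\kappa\leq\kappa_0$, and let $\psi$, $J$, $\omega$, $Q$ be associated with $V$. Then for almost all $t$ and all $z\in\bbC_+$,
\begin{equation}
\partial_t\omega+\partial_z(\kappa^{-1}\omega-Q)-[Q,\omega]
=\frac{\kappa}{2\pi i}\,\psi(z)J^{-1}\biggl(\int_\bbR\frac{\psi^*\calR\psi}{(x-z)^2}\,dx\biggr)\psi(z)^{-1}.
\label{c4}
\end{equation}
\end{lemma}
\begin{proof}
By parts (ii) and (iii) of Lemma~\ref{lma.c1}, the derivatives $\partial_t\psi$ and $\psi'$ exist in $H^3(\mu)$ for almost all $t$. Put $M=1-\kappa V$ and
$$
F=\partial_t\psi+\kappa^{-1}\psi'-Q\psi,\qquad G=\psi^*MF=J\psi^{-1}F.
$$
Then $G\in H^3(\mu)$. Differentiating the identity $\psi^*M\psi=J$ in $t$ and in $x$, we find that on $\bbR$,
$$
G+G^*=\partial_tJ+\psi^*\bigl(\kappa\,\partial_tV+V'-MQ-Q^*M\bigr)\psi.
$$
By $V'=Q+Q^*$ and \eqref{c2}, the right hand side equals $\partial_tJ+\kappa\psi^*\calR\psi$. Hence, by \eqref{c1},
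$$
\partial_zG(z)=\frac{\kappa}{2\pi i}\int_\bbR\frac{\psi^*\calR\psi}{(x-z)^2}\,dx.
$$
On the other hand, in $\bbC_+$ we have
\begin{gather*}
\psi\,\partial_z(\psi^{-1}\partial_t\psi)\,\psi^{-1}=\partial_t\omega,\qquad
\psi\,\partial_z(\psi^{-1}\partial_z\psi)\,\psi^{-1}=\partial_z\omega,\\
\psi\,\partial_z(\psi^{-1}Q\psi)\,\psi^{-1}=\partial_zQ+[Q,\omega].
\end{gather*}
So the left hand side of \eqref{c4} equals $\psi J^{-1}(\partial_zG)\psi^{-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.a3}(i): the commutator estimate}
We may assume that $I$ is compact. Let $\norm{\cdot}_3$ be the norm in $L^3(I\times\bbR,dt\,d\mu)$. Translations by at most $1$ are uniformly bounded in this norm. By \eqref{a8},
$$
\Omega(\eps):=\sup_{\abs{h}\leq\eps}\norm{\delta_hU}_3=o(\eps^{1/3}).
$$
In this proof $0<\eps\leq1$, and all constants are independent of $\eps$.

Let $\bbE$ denote the average over independent variables $a,b$, each distributed with the density $\eps^{-1}\chi(\cdot/\eps)$, where $\chi$ is a smooth probability density supported in $[-1,1]$. Put
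$$
V=\bbE\,\tau_aU,\qquad W=\tau_aU-\tau_bU.
$$
By \eqref{a5}, the function $V$ satisfies the hypotheses of Lemma~\ref{lma.c2}. For any quadratic map $q$, we have $\bbE\,q(\tau_aU)-q(V)=\frac12\bbE\,q(W)$. Apply this to $q=\calN(\cdot,\varphi)$ and to the matrix square. Using the equation for $\tau_aU$ and the constraint $U^2=1$, we obtain
\begin{equation}
\int_\bbR\calR\varphi\,dx=\frac12\,\bbE\Bigl(\calN(W,\varphi)+\frac12\int_\bbR W^2\varphi'\,dx\Bigr).
\label{c5}
\end{equation}

Fix $z\in\bbC_+$ and $\kappa\in(0,\kappa_0]$. The entries of the integral in \eqref{c4} are finite sums of entries of expressions \eqref{c5} with
$$
\varphi(t,x)=\frac{\phi(t,x)}{(x-z)^2},
$$
where $\phi$ is the product of an entry of $\psi_V^*$ and an entry of $\psi_V$. We have $\norm{\delta_hV}_3\leq C\abs{h}^{1/3}$ and $\norm{V'}_3\leq C\Omega(\eps)/\eps\leq C\eps^{-2/3}$. So by Lemma~\ref{lma.c1}, for $\abs{h}\leq1$,
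\begin{equation}
\abs{\phi}\leq C,\qquad
\norm{\delta_h\phi}_3\leq C\min\bigl(\abs{h}^{1/3},\abs{h}\eps^{-2/3}\bigr),\qquad
\norm{\phi'}_3\leq C\eps^{-2/3}.
\label{c6}
\end{equation}
Up to a change of $C$, these bounds are preserved if we mollify $\phi$ in $x$ and cut it off at infinity. Since $\calR$ is bounded for fixed $\eps$, it suffices to estimate \eqref{c5} for smooth compactly supported $\phi$ which satisfy \eqref{c6}.

Uniformly in $a$ and $b$, we have
$$
\abs{W}\leq C,\qquad \norm{W}_3\leq C\Omega(\eps),\qquad
\norm{\delta_hW}_3\leq C\min(\abs{h},\eps)^{1/3},\quad\abs{h}\leq1.
$$
By H\"older's inequality, the last integral in \eqref{c5} has $L^1(I)$ norm at most
$$
C\norm{W}_3^2\bigl(1+\norm{\phi'}_3\bigr)\leq C\Omega(\eps)^2\eps^{-2/3}.
$$
In the double integral $\calN(W,\varphi)$, write $y=x+h$. The region $\abs{h}>1$ contributes at most $C\int\abs{W}\abs{\varphi}\,dx$, whose $L^1(I)$ norm is $O(\Omega(\eps))$. For $\abs{h}\leq1$ we use the bounds
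$$
\abs{[W,\tau_hW]}\leq2\abs{W}\abs{\delta_hW},\qquad
\abs{\delta_h\varphi}\leq C\,\frac{\abs{\delta_h\phi}+\abs{h}}{1+x^2}.
$$
The contribution of this region has $L^1(I)$ norm at most
\begin{multline*}
C\int_{-1}^1\norm{W}_3\norm{\delta_hW}_3\bigl(\norm{\delta_h\phi}_3+\abs{h}\bigr)\frac{dh}{h^2}\\
\leq C\Omega(\eps)\biggl(\eps^{-2/3}\int_0^\eps h^{-2/3}dh+\eps^{1/3}\int_\eps^1h^{-5/3}dh\biggr)
\leq C\Omega(\eps)\eps^{-1/3}.
\end{multline*}
All these quantities tend to zero. Hence the right hand side of \eqref{c4} tends to zero in $L^1(I)$ as $\eps\to0$.

For every $t$ we have $V(t)\to U(t)$ in $L^3(\mu)$. By Lemma~\ref{lma.c1}, the functions $\omega$ and $Q$ converge to those associated with $U$, locally uniformly in $z$ and boundedly in $t$. Thus the functions associated with $U$ satisfy
$$
\partial_t\omega+\partial_z(\kappa^{-1}\omega-\omega_1)=[\omega_1,\omega],\qquad 0<\kappa\leq\kappa_0.
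$$
Expanding in powers of $\kappa$, we obtain \eqref{a7}. \qed

\subsection{Proof of Theorem~\ref{thm.a3}(ii): renormalised solutions are unique}
Let $U$, $\wt U$ be renormalised solutions with $U(s)=\wt U(s)$. For $0<r\leq\frac12$, put
$$
\Delta(t,r)=\sup_{n\geq1}\ \sup_{\abs{z-i}\leq r}C_0^{-n}\abs{\omega_n(t,z)-\wt\omega_n(t,z)}.
$$
By \eqref{c3}, we have $\Delta\leq2$. Subtract the equations \eqref{a7} for $U$ and $\wt U$ and integrate in time. We estimate the $z$-derivative by Cauchy's inequality and the commutator by \eqref{c3}. This gives
$$
\Delta(t,r)\leq\frac{C_1}{r'-r}\biggl|\int_s^t\Delta(t',r')\,dt'\biggr|,\qquad r<r'\leq\tfrac12,
$$
with an absolute constant $C_1$. Iterating $m$ times with $r'-r=1/(4m)$, we get
$$
\Delta(t,\tfrac14)\leq2\,\frac{(4mC_1\abs{t-s})^m}{m!}\leq2\,(12C_1\abs{t-s})^m.
$$
Let $\abs{t-s}<1/(12C_1)$. Then $\omega_1=\wt\omega_1$ near $z=i$, and therefore in the whole of $\bbC_+$. Since $\omega_1=\partial_z\Pi U$ and $U$, $\wt U$ are Hermitian, the difference $U(t)-\wt U(t)=c(t)$ does not depend on $x$.

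Take $\varphi\in C_0^\infty(\bbR)$ with integral $1$, and put $\varphi_L(x)=\varphi(x/L)$. By scaling, $\calN(U,\varphi_L)=\calN(U(L\,\cdot),\varphi)$ is bounded uniformly in $L$, and the same is true for $\wt U$. So \eqref{a5} gives $L\abs{c(t)}\leq C\abs{t-s}$ for all $L$, that is, $c(t)=0$.

We have proved that $U=\wt U$ on a neighbourhood of $s$ whose length is an absolute constant. Repeating the argument, we cover $I$. \qed

\subsection{A sufficient condition for \eqref{a8}}

\begin{lemma}\label{lma.c3}
Let $U\in C(I;\calM)$ and $1<p\leq3$. If $E_p(U(\cdot))\in L^1_{\rm loc}(I)$, on the line or on the circle, then \eqref{a8} holds.
\end{lemma}
\begin{proof}
Let $\eta(h)$ be the norm of $\delta_hU$ in $L^p(I'\times\Lambda)$. The function $\eta$ is even, $\eta(h)\leq\eta(a)+\eta(h-a)$, and $\int\eta(a)^pa^{-2}da<\infty$. Averaging over $a\in(0,h)$, we get
$$
\eta(h)^p\leq\frac{2^p}h\int_0^h\eta(a)^p\,da\leq2^ph\int_0^h\frac{\eta(a)^p}{a^2}\,da=o(h).
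$$
Since $U$ is bounded, the integral in \eqref{a8} is at most $C\eta(h)^p$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The flow of the half-wave maps equation}\label{sec.d}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The isometry $W_t$}
We regard $U\in\calM_{\rm per}$ as a multiplication operator in $L^2(\bbT;\bbC^2)$. Put $\bbP_-=1-\bbP$, and let $Z$ be the multiplication by $e^{ix}$. We will use the classical theorems on the Hankel operator $\bbP_-U\bbP$ with a bounded Hermitian symbol $U$, see \cite[Chapters 1 and 6]{Peller}:
\begin{enumerate}[\rm (a)]
\item
its norm is equivalent to the $\BMO$ seminorm of $U$, and it is compact if and only if $U\in\VMO$;
\item
for $1<p<\infty$, its Schatten $p$-norm is equivalent to $E_p(U)^{1/p}$, and for $p=2$ these quantities are proportional.
\end{enumerate}
Define
$$
A=\bbP U\bbP-\bbP_-U\bbP_-,\qquad Z_t=Ze^{itA}.
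$$
The operator $2A$ is the anti-commutator of the involutions $U$ and $\bbP-\bbP_-$, so it commutes with both of them. Thus the unitary operator $Z_t$ commutes with $U$, and it maps $\Ran\bbP$ onto $Z\Ran\bbP$.

It follows that the subspaces $Z_t^n\bbC^2$, $n\in\bbZ$, are mutually orthogonal. They lie in $\Ran\bbP$ for $n\geq0$ and in $\Ran\bbP_-$ for $n<0$. So the formula
$$
W_t(e^{inx}\xi)=Z_t^n\xi,\qquad n\in\bbZ,\quad\xi\in\bbC^2,
$$
defines an isometry which commutes with $\bbP$ and satisfies $W_tZ=Z_tW_t$. The self-adjoint contraction
$$
\Psi(t)U=W_t^*UW_t
$$
commutes with $Z$. Hence it is the multiplication by a Hermitian matrix function of operator norm at most $1$. The Fourier coefficients of this function are given by
\begin{equation}
\jap{\wh{(\Psi(t)U)}_n\,\xi,\xi'}=\jap{U\xi,Z_t^n\xi'},\qquad\xi,\xi'\in\bbC^2.
\label{d1}
\end{equation}
The operator $W_t$ is strongly continuous in $(t,U)\in\bbR\times\calM_{\rm per}$, because $A$ is. In particular, the coefficients \eqref{d1} are continuous in $(t,U)$.

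\begin{lemma}\label{lma.d1}
If $U\in\calM_{\rm per}\cap\VMO$, then $W_t$ is unitary.
\end{lemma}
\begin{proof}
The subspace $\calK=\Ran W_t$ reduces $Z_t$ and $\bbP$. Hence $\calK^\perp=X_+\oplus X_-$, where $X_+\subset\Ran\bbP$ and $X_-\subset\Ran\bbP_-$. Elements of $X_+$ are orthogonal to the constants, so $X_+\subset Z_t\Ran\bbP$. Therefore $X_+$ reduces $Z_t$, and then so does $X_-$.

Let $f=Z_t^k\xi$ and $g\in X_-$. For $n\geq-k$,
$$
\jap{Uf,g}=\jap{UZ_t^nf,Z_t^ng}=\jap{\bbP_-U\bbP Z_t^nf,Z_t^ng}.
$$
As $n\to+\infty$, the vectors $Z_t^nf$ tend to zero weakly. Since $\bbP_-U\bbP$ is compact, we get $\jap{Uf,g}=0$. For $g\in X_+$, the same argument applies with $n\to-\infty$ and with the compact operator $\bbP U\bbP_-$.

Thus $\calK$ reduces $U$. Consequently it reduces $A$, and also $Z=Z_te^{-itA}$. As $\calK$ contains the constants, it is the whole space.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.a5}}
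First let $U\in\calM_{\rm per}\cap\VMO$, and put $U(t)=\Psi(t)U$. By Lemma~\ref{lma.d1}, we have $U(t)^2=1$ and
\begin{equation}
\bbP_-U(t)\bbP=W_t^*(\bbP_-U\bbP)W_t.
\label{d2}
\end{equation}
By (a) and (b), this shows that $U(t)\in\VMO$ and gives the relations stated in part (ii).

For unitary operators, strong continuity of $W_t$ implies that of $W_t^*$. This proves that $U(t)$ is continuous in $(t,U)$ in $L^2$. Since $\bbP_-U\bbP$ is compact, it also proves that \eqref{d2} is continuous in the operator norm, when $U$ varies in $L^2\cap\BMO$. This is the continuity stated in part (i).

Let us check that $U(t)$ is a weak solution. The operator $A$ associated with $U(t)$ is $A(t)=W_t^*AW_t$, and so $W_tZe^{isA(t)}W_t^*=Z_{t+s}$. By \eqref{d1}, this gives $\Psi(s)U(t)=U(t+s)$. It is therefore sufficient to compute the time derivative at $t=0$. For $n\geq0$,
$$
\frac d{dt}Z_t^n\xi'\Big|_{t=0}=i\sum_{k=1}^nZ^k\,\bbP\bigl(Ue^{i(n-k)x}\xi'\bigr)
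=i\sum_{m\geq0}\min(m,n)\,e^{imx}\,\wh U_{m-n}\xi'.
$$
Substituting into \eqref{d1}, we find
$$
\frac d{dt}\wh U_n=-i\sum_{m\geq0}\min(m,n)\,\wh U_{n-m}\wh U_m
=-\frac i2\sum_{m\in\bbZ}\bigl(\abs{m}-\abs{n-m}+n\bigr)\wh U_{n-m}\wh U_m.
$$
The term $n$ in the brackets makes no contribution, because $U^2=1$. Hence
\begin{equation}
\frac d{dt}\wh U_n=-\frac i2\sum_{k+m=n}\bigl(\abs{m}-\abs{k}\bigr)\wh U_k\wh U_m.
\label{d3}
\end{equation}
For $n<0$ this follows by taking adjoints. For periodic maps, \eqref{d3} is equivalent to \eqref{a5}. Indeed, both right hand sides represent $-\frac i2[U,\abs{D}U]$ for smooth $U$, and both are continuous under bounded $L^2$ convergence. By \eqref{d3}, the trace of $U(t)$ remains zero. So $U(t)\in\calM_{\rm per}$, and $U(t)$ is a weak solution. If $U$ is smooth, this solution has constant finite energy. It is then renormalised, by Lemma~\ref{lma.c3} and Theorem~\ref{thm.a3}(i).

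Now let $U\in\calM_{\rm per}$ be arbitrary. We have $\norm{\Psi(t)U}_{L^2}^2\leq2$, and this norm is lower semicontinuous in $(t,U)$. Hence
$$
\calG=\bigcap_{k\geq1}\bigl\{U\in\calM_{\rm per}:\ \norm{\Psi(t)U}_{L^2}^2>2-\tfrac1k\ \text{ for all }\abs{t}\leq k\bigr\}
$$
is a $G_\delta$ set. It contains $\calM_{\rm per}\cap\VMO$, and so it is dense.

Given $U\in\calG$, choose smooth maps $U_j\to U$ in $\calM_{\rm per}$. If $t_j\to t$, then $\Psi(t_j)U_j\to\Psi(t)U$ weakly. The convergence is strong, because all these functions have the same $L^2$ norm. So $\Psi(t)U_j\to\Psi(t)U$ in $\calM$, locally uniformly in $t$. Equations \eqref{a5} and \eqref{a7} pass to the limit, and so $\Psi(t)U$ is a renormalised solution. It is unique by Theorem~\ref{thm.a3}(ii). All parts of the theorem are now proved. \qed

\subsection{Proof of Corollary~\ref{cr.a4}}
Uniqueness follows from Lemma~\ref{lma.c3} and Theorem~\ref{thm.a3}. On the circle, existence and conservation of energy are contained in Theorem~\ref{thm.a5}.

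We will use the following compactness property. Consider a sequence of weak solutions which, for every $R$, is eventually bounded in $L^\infty(\bbR;W^{1/2,2}(-R,R))$. By \eqref{a5}, the integrals of these solutions against a test function are uniformly Lipschitz in $t$. By the Rellich and Arzel\`a--Ascoli theorems, a subsequence converges in $\calM$, locally uniformly in $t$. The limit is a weak solution.

Let $U_0$ have finite energy on the line. The map $U_0^L(x)=U_0(L\tan(x/L))$ has the period $\pi L$, and $U_0^L\to U_0$ in $\calM$ as $L\to\infty$. For $X=L\tan(x/L)$ and $Y=L\tan(y/L)$ we have
$$
\frac{dX\,dY}{(X-Y)^2}=\frac{dx\,dy}{L^2\sin^2((x-y)/L)}=\sum_{k\in\bbZ}\frac{dx\,dy}{(x-y+k\pi L)^2}.
$$
So the energy of $U_0^L$ per period equals $E_2(U_0)$. By Theorem~\ref{thm.a5} and scaling, $U_0^L$ generates a global weak solution with the same energy per period. By compactness and Fatou's lemma, we obtain a global weak solution $U$ with $U(0)=U_0$ and $E_2(U(t))\leq E_2(U_0)$. Now start the same construction from $U(t)$ at time $t$. By uniqueness it produces $U$ again, and so $E_2(U_0)\leq E_2(U(t))$.

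Finally, on the line or on the circle, let $t_j\to t$, and let the data of solutions $U_j$ converge to $U_0$ in the stated norm. By compactness and uniqueness, $U_j(t_j)\to U(t)$ in $\calM$. The energies also converge. Since $E_2^{1/2}$ is a Hilbert seminorm, it follows that $E_2(U_j(t_j)-U(t))\to0$. \qed

\subsection{Sharpness of Theorems~\ref{thm.a3}(i) and \ref{thm.a5}(i)}

\begin{proposition}\label{prp.d2}
Let $U_0(x)=\sign(\sin x)\,\sigma_3$.
\begin{enumerate}[\rm (i)]
\item
$U(t)=U_0$ is a weak solution for which the integral in \eqref{a8} is $O(\abs{h})$.
\item
There is no renormalised solution with $U(0)=U_0$ on any interval $[0,t_0]$, $t_0>0$.
\item
No sequence of finite energy solutions whose data converge to $U_0$ in $\calM_{\rm per}$ converges in $C([0,t_0];\calM_{\rm per})$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (i) is clear, since the values of $U_0$ commute. Part (iii) follows from (ii), because the limit would be renormalised.

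Suppose that $U$ is a solution as in (ii). Conjugation by $e^{i\theta\sigma_3}$ preserves $U_0$, \eqref{a5} and \eqref{a7}. By Theorem~\ref{thm.a3}(ii), it preserves $U(t)$, and so $U(t)$ is diagonal. Then $\psi$ is diagonal too. By Lemma~\ref{lma.c1}(i), its entries are invertible in $H^\infty(\mu)$, and $\abs{\psi_{jj}}^2(1-\kappa U_{jj})$ is constant. It follows that
$$
\omega=-\partial_z\Pi\log(1-\kappa U),\qquad \omega_n=\tfrac1n\,\partial_z\Pi(U^n).
$$
In particular, $\omega_2=0$ and $\omega_3=\omega_1/3$. Equation \eqref{a7} with $n=2$ gives $\partial_z\omega_1=0$. By \eqref{c1}, $\omega_1(iy)\to0$ as $y\to\infty$, and so $\omega_1=0$. Hence $U(t)$ is constant in $x$ for every $t$. This is false at $t=0$.
\end{proof}

\appendix

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The continuum limit of the Haldane--Shastry chain}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

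Consider classical spins $\bs_k(t)\in\bbS^2$, $k\in\bbZ/N\bbZ$, which evolve according to
$$
\frac{d\bs_k}{dt}=\bs_k\times(L_N\bs)_k,\qquad
(L_N\bs)_k=\frac1{2N}\sum_{j\neq k}\frac{\bs_k-\bs_j}{\sin^2(\pi(j-k)/N)}.
$$
The energy $\mathcal E_N=\frac1N\sum_k\bs_k\cdot(L_N\bs)_k$ is conserved. Let $\bu_N(t)$ be the step function equal to $\bs_k(t)$ on $[2\pi k/N,2\pi(k+1)/N)$. The compactness argument below is standard, compare \cite{LSok}. Corollary~\ref{cr.a4} identifies the limit.

\begin{proposition}
Suppose that $\sup_N\mathcal E_N<\infty$ and $\bu_N(0)\to\bu_0$ in $L^2(\bbT)$. Then $E_2(\bu_0)<\infty$, and $\bu_N(t)$ converges in $L^2(\bbT)$, locally uniformly in $t\in\bbR$, to the finite energy solution of \eqref{a4} with the datum $\bu_0$.
\end{proposition}
\begin{proof}
Let $\wh\bs_n=\frac1N\sum_k\bs_ke^{-2\pi ikn/N}$ for $-N/2<n\leq N/2$. The operator $L_N$ has the symbol $\ell_N(n)=\abs{n}(1-\abs{n}/N)\geq\abs{n}/2$. Thus
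$$
\sum_n\abs{\wh\bs_n}^2=1,\qquad \sum_n\abs{n}\abs{\wh\bs_n}^2\leq2\mathcal E_N,
$$
and
$$
\frac{d\wh\bs_n}{dt}=\frac12\sum_{k+m\equiv n\ ({\rm mod}\ N)}\bigl(\ell_N(m)-\ell_N(k)\bigr)\,\wh\bs_k\times\wh\bs_m.
$$
The periodic extension of $\ell_N$ is even and has the Lipschitz constant $1$. So the coefficients in the last sum are bounded by $\abs{n}$, and $\abs{d\wh\bs_n/dt}\leq\abs{n}$.

It follows that any subsequence of the sequences $(\wh\bs_n)$ has a further subsequence which converges in $\ell^2(\bbZ)$, locally uniformly in $t$. The limit is the sequence of Fourier coefficients of a function $\bu(t)$ of norm one and of bounded energy. This function satisfies the vector form of \eqref{d3}.

For fixed $n$, the $n$'th Fourier coefficient of $\bu_N$ is $\wh\bs_n(1+O(1/N))$. Since $\bu_N$ and $\bu$ have the same norm, $\bu_N\to\bu$ in $L^2(\bbT)$ along the subsequence, locally uniformly in $t$. In particular, $\bu$ takes values in $\bbS^2$ and $\bu(0)=\bu_0$. By Corollary~\ref{cr.a4}, the limit does not depend on the subsequence. Hence the whole sequence converges.
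\end{proof}

\end{document}
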